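\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Rh}{\widehat{R}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\tor}{\mathrm{tor}}
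\newcommand{\CL}{\mathit{CL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Instanton Floer homology of graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the instanton Floer homology over $\C$ of the boundary of an arbitrary plumbing, as a module over the point class. The graph may have cycles and vertices of positive genus, and its intersection form may be indefinite or degenerate. The answer is the cohomology of an explicit complex of sheaves on a power of an elliptic surface. For trees of spheres it is lattice homology, which extends the theorem of Alfieri, Baldwin, Dai and Sivek on almost-rational plumbings. The proof rests on a gluing theorem along tori, separating or not.
\end{abstract}
\maketitle

\section{Introduction}

Alfieri, Baldwin, Dai and Sivek \cite{ABDS} proved that for an almost-rational plumbing $\Gamma$, the even part of the framed instanton homology $I^\#(Y_\Gamma)$ is isomorphic to a version of lattice homology. Their proof is an induction with the surgery triangle, in which one term must be an L-space. It therefore applies to a special class of negative-definite trees of spheres.

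Outside this class, Mu\~noz \cite{Mu} and Chen--Scaduto \cite{CS} treated a surface times a circle, and Li--Ye \cite{LY} computed $I^\#$ for many Seifert fibered spaces of nonzero orbifold degree. On the Heegaard Floer side, Zemke \cite{Ze} identified lattice homology with $\mathit{HF}^-$ over $\Z/2$ for all trees of spheres. Very recently, an isomorphism between sutured instanton and sutured Heegaard Floer homology was announced in \cite{SHI}; see also \cite{BLSY}. We do not use these comparisons. For a closed manifold the sutured theory gives $I^\#$, which counts the Jordan blocks of the point class on Floer's groups but does not record their sizes \cite[Theorem 1.3]{Sc}.

In this paper we compute the whole module, for every graph manifold and every bundle. This includes the links of all normal surface singularities, with no restriction on $b_1$.

Our method is to identify the category that instanton theory assigns to a torus with a category of sheaves on the elliptic curve of the Fintushel--Stern blow-up formula \cite{FS}. A plumbed manifold is built from solid tori, mapping cylinders, and copies of a pair of pants times a circle. We determine the invariants of these pieces from their homology, by obstruction theory.

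Several ideas here come from elsewhere. Categories of $3$-manifolds with boundary go back to Donaldson and Fukaya, and Ye \cite{Ye} gives a general treatment of higher homotopies in instanton theory. The plan of cutting along tori follows \cite{Ze}. The Tate curve appears in the Floer theory of the torus in \cite{LP}, and line bundles on powers of an elliptic curve are attached to linking matrices in \cite{GKMP}. Our factor for the genus has the form familiar from Rozansky--Witten theory \cite{RW}. The use of a relation among Dehn twists to prove generation is due to Seidel \cite{Se}.

\subsection{Statement of results}
Let $R=\C[x]$, where $x$ acts on instanton homology as the point class. Put $U=x^2-4$, and let $\Rh\cong\C[[U]]\times\C[[U]]$ be the $U$-adic completion of $R$. In Section~\ref{sec:sums} we attach an $\Rh$-module $I^-(Y,\lambda)$ to each closed $3$-manifold $Y$ with a multicurve $\lambda$. It is an inverse limit of Floer groups of connected sums, and it equals Floer's group $I(Y,\lambda)$ when $\lambda$ is admissible. All isomorphisms below respect relative $\Z/2$-gradings.

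Let $E\to\operatorname{Spec}R$ be the family of projective cubics
\[
\eta^2=\xi^3-x\xi^2+\xi .
\]
It is a smooth surface, with nodal fibers over $x=\pm2$. Let $o$ be the section at infinity, $o'$ the section $(0,0)$, and $\iota$ the involution $\eta\mapsto-\eta$. Let $\cJ_+$ and $\cJ_-$ be the ideal sheaves in $E\times_RE$ of the diagonal and of the graph of $\iota$, regarded as sheaves on $E\times E$. Put $\Omega^\bullet=\cO_E\oplus\Omega^1_{E/\C}[1]\oplus\Omega^2_{E/\C}[2]$.

Let $\Gamma$ be a connected plumbing graph with vertex set $\cV$. A vertex $v$ has framing $m_v$, genus $g_v\ge0$ and degree $d_v$, and an edge $e$ has a sign $\epsilon(e)$. Let $\lambda\subset Y_\Gamma$ consist of $\lambda_v\geq 0$ circle fibers over each vertex $v$. On the product $E^\cV$ over $\C$, define
\begin{equation}\label{eq:F}
\cF(\Gamma,\lambda)=\bigotimes_{v}p_v^*\Big(\cO\big((m_v-\lambda_v)o+(d_v+\lambda_v)o'\big)\otimes(\Omega^\bullet)^{\otimes g_v}\Big)\otimes\bigotimes_{e=vw}p_{vw}^*\cJ_{\epsilon(e)},
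\end{equation}
where all tensor products are derived.

\begin{theorem}\label{thm:main}
For every such $\Gamma$ and $\lambda$ there is an isomorphism of $\Rh$-modules
\[
I^-(Y_\Gamma,\lambda)\cong H^*(E^\cV,\cF(\Gamma,\lambda))\otimes_R\Rh .
\]
For every admissible $Z$, the vector space $I(Y_\Gamma\#Z)$ is the homology of $\RG(\cF(\Gamma,\lambda))\otimes^{\mathbf L}_RI(Z)$. In particular, $I^\#(Y_\Gamma,\lambda)$ is the homology of $\RG(\cF(\Gamma,\lambda))\otimes_R^{\mathbf L}R/(x-2)$.
\end{theorem}

The bundles not represented by fibers are treated in Proposition~\ref{prop:odd}. For trees of spheres, the answer can be written in terms of the lattice complex $\CL(\Gamma)$ over $\C[U]$, recalled in Section~\ref{sec:plumb}.

\begin{theorem}\label{thm:lattice}
Let $\Gamma$ be a tree with all genera zero and arbitrary framings, and let $\CL(\Gamma)^\wedge$ be the $U$-adic completion of $\CL(\Gamma)$. Then
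\[
I^-(Y_\Gamma)\cong H_*(\CL(\Gamma)^\wedge)^{\oplus2}
\]
as $\C[[U]]$-modules, and $I^\#(Y_\Gamma)\cong H_*(\CL(\Gamma)/U)$.
\end{theorem}

If $\Gamma$ is almost-rational, then $H_q(\CL(\Gamma))=0$ for $q>0$ by \cite{Ne}. The even part of $H_*(\CL(\Gamma)/U)$ is then $H_0(\CL(\Gamma))/U$, which is the space $\mathbb H(\Gamma)$ of \cite{ABDS}. This recovers their Theorem 1.1.

Both results come from a gluing theorem that holds for all $3$-manifolds with torus boundary. Let $D_U(E^k)$ be the $\Z/2$-graded derived category of quasi-coherent sheaves on $E^k$ that are supported on $U=0$ in each factor.

\begin{theorem}\label{thm:glue}
A compact connected $3$-manifold $M$ with a multicurve, bounded by $k\ge1$ parametrized tori, has an invariant $\cK(M)\in D_U(E^k)$, defined up to shift. Gluing two boundary tori, of the same manifold or of different ones, corresponds to derived restriction to the diagonal followed by pushforward, provided that some boundary remains. If $X$ and $X'$ each have one boundary torus, then $I^-(-X\cup X')\cong\Ext^*(\cK(X),\cK(X'))$.
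\end{theorem}

We do not treat integer coefficients or the $\Z/8$-grading, and we do not compare \eqref{eq:F} with $\mathit{HF}^-$ for general graphs.

\subsection{Organization}
Section~\ref{sec:back} collects the results that we quote. Section~\ref{sec:pieces} constructs the category of a torus, and Section~\ref{sec:cat} computes it. We prove Theorem~\ref{thm:glue} in Section~\ref{sec:trace} and Theorem~\ref{thm:main} in Section~\ref{sec:iso}. Section~\ref{sec:lat} contains the proof of Theorem~\ref{thm:lattice} and an example.

\section{Background}\label{sec:back}

\subsection{Instanton homology}
Three-manifolds are oriented and carry multicurves, and cobordisms carry surfaces, called decorations. These specify $U(2)$-bundles, and we often omit them from the notation. A connected $3$-manifold is \emph{admissible} if it contains an \emph{odd} closed oriented surface, meaning one that meets the multicurve an odd number of times. For closed admissible $Y$, let $C(Y)$ and $I(Y)$ be the Floer complex and homology over $\C$ for the determinant-one gauge group. We use the following facts; see \cite{Do}, \cite[Section 7]{KM1} and \cite{Sc}.

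We have $I(-Y)=I(Y)^*$, and $I(Y)=0$ if $Y$ contains an odd sphere. The operator $x$ has degree $4$ mod $8$, so $I(Y)$ is isomorphic to its pullback under $x\mapsto-x$. The operator $U$ is nilpotent \cite[Theorem 9]{Fr}, and it vanishes if $Y$ contains an odd torus. On $S^1\times\Sigma_g$ with multicurve $S^1$, its order of nilpotence is $2\lceil g/2\rceil-1$ \cite{CS}. A torus bundle with odd fiber has $I\cong R/U$, supported in one degree mod $4$. Finally, $I(Y\#T^3)$ is two copies of $I^\#(Y)$.

\subsection{Cobordism maps}\label{sec:cob}
\emph{The exact triangle} \cite[Section 2]{Sc}. Take a surgery triad with a multicurve in the knot complement, and add the core of the filling to the multicurve in exactly one of the three manifolds. If all three are admissible, the $2$-handle maps form an exact triangle. The handle between the two manifolds without the added core is undecorated. For a two-component link, the total complex of the square formed from two consecutive fillings of each component is quasi-isomorphic to the complex of the manifold with the third filling on both \cite[Section 6]{Sc}.

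\emph{Excision} \cite[Theorem 7.7]{KM1}, \cite[Section 5]{KM2}. Suppose that a manifold is cut along two tori, each meeting the multicurve once, and reglued crosswise. The resulting cobordism induces an isomorphism between the subspaces on which $x=2$ on every component, and likewise for $x=-2$.

\emph{The blow-up formula} \cite{FS}. There are series $B(t)=1+O(t^4)$ and $S(t)=t+O(t^3)$ in $R[[t]]$ with the following property. Blowing up a cobordism and inserting $e^{t\mu(e)}$, for the exceptional class $e$, multiplies its map by $B(t)$. If $\pm e$ is added to the decoration, the factor is $\pm S(t)$. The formula is stated in \cite{FS} for closed manifolds. Its proof uses only relations in neighborhoods of embedded spheres, so it holds for cobordisms between admissible manifolds; compare \cite[Section 5]{BS}. Put $Q=BS'-SB'$. The expression of $B$ and $S$ by sigma functions in \cite{FS} gives
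\begin{equation}\label{eq:quartic}
Q^2=B^4-xB^2S^2+S^4 .
\end{equation}

\subsection{Connected sums}\label{sec:sums}
We use Fukaya's connected sum theorem \cite{Fu}, in the form proved in \cite[Section 7.4]{Do} and \cite[Section 9]{Sc}. For admissible $Y$ and $Z$, the $1$-handle and $3$-handle cobordisms induce an exact sequence
\begin{equation}\label{eq:fukaya}
0\to\coker(x\otimes1-1\otimes x)\to I(Y\#Z)\to\ker(x\otimes1-1\otimes x)\to0,
\end{equation}
where the operator acts on $I(Y)\otimes_\C I(Z)$.

In particular, every homogeneous $R$-linear map $\phi\colon I(Z)\to I(Z')$ lifts to a class in $I(-Z\#Z')$. Gluing in this class along the punctured $Z$ gives a map $I(Y\#Z)\to I(Y\#Z')$ for every closed $Y$. These maps commute with cobordisms of $Y$. For admissible $Y$ they induce $\pm1\otimes\phi$ on the outer terms of \eqref{eq:fukaya}, since the relevant composite cobordisms agree after cancelling a pair of handles.

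Let $Z_k=S^1\times\Sigma_{2k-1}$. Then $I(Z_k)$ has a homogeneous summand $R/U^{2k-1}$. Define $I(Z_k)\to I(Z_{k+1})$ to be multiplication by $U^2$ between these summands and zero on a complement, and fix lifts of these maps. The direct limit is $J=R[U^{-1}]/R$. The residue map $J\to\C$ gives compatible classes $\varepsilon_k\in I(-Z_k)$, which generate $\varprojlim I(-Z_k)\cong\Rh$. For any closed connected $Y$, define
\[
I^-(Y)=\varprojlim_k I(Y\#-Z_k).
\]

\begin{lemma}\label{lem:limit}
For admissible $Y$, the handle maps and the classes $\varepsilon_k$ give isomorphisms $\varinjlim I(Y\#Z_k)\to I(Y)$ and $I(Y)\to I^-(Y)$.
\end{lemma}
\begin{proof}
Take the direct limit of \eqref{eq:fukaya}. The left term becomes $I(Y)\otimes_RJ=0$. The right term becomes $\Hom_R(I(Y)^*,J)$, which the residue identifies with $I(Y)$. The second map is dual to the first map for $-Y$.
\end{proof}

\subsection{Plumbings}\label{sec:plumb}
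Our graphs may have multiple edges but have no loops. The sign of an edge is its contribution to the intersection form $(\cdot,\cdot)$ on $\Z^\cV$. Every closed connected oriented graph manifold is $Y_\Gamma$ for some connected $\Gamma$ of this kind \cite{Neu}.

For a tree, $\CL(\Gamma)$ is the free $\C[U]$-module on pairs $[k,I]$, with $k$ a characteristic vector and $I\subset\cV$, graded by $|I|$ \cite{Ne,OSS}. Put $w_k(y)=-((y,y)+k(y))/2$, and let $w(k,I)$ be the maximum of $w_k$ on $\{0,1\}^I$. With the usual signs for the faces of a cube,
\[
\partial[k,I]=\sum_{v\in I}\pm\Big(U^{w(k,I)-w(k,I-v)}[k,I-v]-U^{w(k,I)-w_k(v)-w(k+2v^*,I-v)}[k+2v^*,I-v]\Big),
\]
where $v^*=(v,\cdot)$.

\section{Manifolds with torus boundary}\label{sec:pieces}

\subsection{Construction}
Fix an oriented torus $T$. A \emph{piece} is a compact connected $3$-manifold with a multicurve in its interior, each of whose boundary components is identified with $T$ (outgoing) or with $-T$ (incoming). A \emph{filling} is a piece whose boundary is one outgoing torus. A \emph{closure} of a piece is formed by attaching an admissible filling $X$ to each incoming torus and the reverse $-X$ of one to each outgoing torus. Closed pieces are required to be admissible, so all closures are admissible.

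Let $\sG$ be a connected graph, with loops allowed, whose vertices are labelled by closures $Y_a$. Each edge is labelled by a handle to be attached to $\bigsqcup Y_a$, and the attaching regions are disjoint. We allow two kinds of handle:
\begin{itemize}
\item a product $X\times[-1,1]$, attached along a filling $X$ at one end of the edge and a filling $-X$ at the other;
\item for a loop, a decorated $2$-handle in the interior of the piece.
\end{itemize}
Attaching all the handles gives a cobordism $W_\sG$ from $\bigsqcup Y_a$ to a closure $Y_\sG$ of the glued piece. Collars $T\times[0,1]$ are absorbed when gluing. We need only graphs without label-preserving automorphisms.

\begin{proposition}\label{prop:families}
There are maps $m_\sG\colon\bigotimes_aC(Y_a)\to C(Y_\sG)$, equal to the cobordism map when $\sG$ has one edge, such that
\begin{equation}\label{eq:families}
d\,m_\sG\pm m_\sG\,d=\sum_\tau\pm\,m_{\sG/\tau}\circ(m_\tau\otimes1).
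\end{equation}
The sum is over proper connected subgraphs $\tau$ with at least one edge.
\end{proposition}
\begin{proof}
This is the construction of \cite{Bl} and \cite[Section 6]{Sc}, with more general handles. Attaching the handles of $\tau$ first gives a connected separating hypersurface $Y_\tau\subset W_\sG$, which cuts $W_\sG$ into $W_\tau$ and $W_{\sG/\tau}$. Two of these are disjoint if the subgraphs are nested or share no vertex. This is the face structure of the graph associahedron $K_\sG$ of the line graph of $\sG$ \cite{CD}, a convex polytope with facets $K_\tau\times K_{\sG/\tau}$.

Choose metrics and perturbations over $K_\sG$ by induction on the number of edges. On each facet take the product of the families already chosen, broken along $Y_\tau$. These agree on overlaps. The identifications of the composite cobordisms with $W_\sG$ depend only on attaching times and collar lengths, which vary in convex sets. So the family extends over $K_\sG$, and we take a generic extension. Every component of every broken cobordism has an admissible end, so there are no reducibles. Let $m_\sG$ count isolated solutions. Then \eqref{eq:families} is the boundary formula of \cite[Section 3.9]{KM2}.

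For orientations, give each piece a nowhere vanishing vector field that points out along outgoing tori and in along incoming ones, and use its negative on $-X$. These fields make the cylinders and the handles $X\times[-1,1]$ almost complex. The rest of the cobordism is a product of $T$ with a surface, and we give it the product structure. As in \cite[Section 5.1]{KM2}, this orients the moduli spaces compatibly with cutting, after each $C(Y)$ is tensored with a graded line. The signs in \eqref{eq:families} are then the boundary orientations of $K_\sG$.

For a cobordism in the interior of a piece, the product handles identify the orientations belonging to any two closures. These identifications are transitive, by associativity of gluing. So a choice of orientation for one closure gives compatible choices for all.
\end{proof}

We now read off \eqref{eq:families} for particular graphs. Call a vertex \emph{trivial} if its piece is $T\times[0,1]$ with the empty multicurve.

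(1) Chains of trivial vertices define a $\Z/2$-graded $A_\infty$-category $\cC$. Its objects are the admissible fillings, and its morphism complexes are $C(-X\cup X')$. The relative invariant of $X\times[0,1]$ is a homological unit. Let $\cD$ be the derived category of right $\cC$-modules. Morphism groups will include both parities.

(2) Trees with one nontrivial vertex $M$ make the complexes of the closures of $M$ into an $A_\infty$-multimodule $C_M$, with one variable for each boundary torus. If $M$ has one outgoing and $k$ incoming tori, tensoring with $C_M$ gives a functor $F_M\colon\cD^k\to\cD$, which preserves cones and sums in each variable. In particular, every filling $X$, admissible or not, gives an object $[X]\in\cD$.

(3) Adding a loop shows that a $2$-handle in $M$ induces a morphism of multimodules. Adding two gives a homotopy commutative square, which on each closure is the square of Section~\ref{sec:cob}. A change of auxiliary choices can be treated as such a loop, and it induces a quasi-isomorphism. Thus, up to shift, $C_M$ depends only on the diffeomorphism type of $M$ relative to its boundary and on the mod $2$ class of its multicurve.

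(4) Join an outgoing torus to an incoming one by chains of trivial vertices. The corresponding maps form a morphism, the \emph{gluing map}, to the multimodule of the glued piece. Its source is the bar complex of $C_M\otimes_\cC C_{M'}$ if the tori lie on different pieces. It is the Hochschild complex of $C_M$ if they lie on the same piece. Graphs with two such chains show that any two gluing maps commute up to homotopy.

\subsection{First properties}

\begin{lemma}\label{lem:sep}
The gluing map for two different pieces is a quasi-isomorphism if some boundary remains, or if one of the pieces is admissible.
\end{lemma}
\begin{proof}
Fill the remaining boundary. One side becomes admissible, say $-X$ with $X\in\cC$. Gluing with the unit of $X$ identifies the left module of this side with $\cC(X,-)$. Yoneda's lemma then gives
\begin{equation}\label{eq:yoneda}
C_{-X}\otimes_\cC\cN\simeq\cN(X),\qquad\text{naturally in }\cN\in\cD.
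\end{equation}
Under this identification the gluing map is induced by a product cobordism.
\end{proof}

\begin{lemma}\label{lem:hom}
For any filling $X$, the object $[X]$ is the homotopy colimit of the objects $[X\#Z_k]$. For any fillings $X$ and $X'$,
\[
\Hom([X],[X'])\cong I^-(-X\cup X'),
\]
and this is also the space of natural transformations between the homologies of $[X]$ and $[X']$.
\end{lemma}
\begin{proof}
Each $[X\#Z_k]$ is representable. So the natural maps of Section~\ref{sec:sums} define compatible morphisms $[X\#Z_k]\to[X\#Z_{k+1}]\to[X]$. The first claim follows from Lemma~\ref{lem:limit}. The others follow from Yoneda's lemma and the Milnor sequence, whose $\varprojlim^1$ term vanishes because Floer groups are finite-dimensional.
\end{proof}

In particular, $I^-$ does not depend on the choices in Section~\ref{sec:sums}. Also, a cobordism between fillings relative to the boundary, with $\mu$-classes inserted, defines a morphism $\alpha$ in $\cD$ up to sign. By \eqref{eq:yoneda}, $F_M(\alpha)$ is induced by the same cobordism placed inside the glued manifold.

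\section{The category of the torus}\label{sec:cat}

\subsection{Solid tori}
Choose a basis $c,c'$ of $H_1(T)$ such that $(-1)$-surgery on $c\subset T\times[0,1]$ is the mapping cylinder of the twist $c'\mapsto c'+c$. Call this piece $\sD$. Then $(-1)$-surgery on $c'$ is the mapping cylinder of $c\mapsto c-c'$. Let $\sH$ be this second piece, with multicurve $c'$. Here and below, framings are measured against $T$.

Let $V_n$ be the solid torus with meridian $c'+nc$, and $V_\infty$ the one with meridian $c$. Then $-V_n\cup V_m$ is $(m-n)$-surgery on the unknot. For $i=(n,\epsilon)\in\Z\oplus\Z/2$, put $|i|=n$, let $V_i$ be $V_n$ with $\epsilon$ copies of the core as multicurve, and let $O_i=[V_i]$. Let $\sP$ be the product of a pair of pants and a circle, with fiber $c$, two incoming tori and one outgoing torus. We parametrize it so that $F_\sP(O_i,O_j)\cong O_{i+j}$ up to shift.

A $(-1)$-framed $2$-handle along $c$ is a cobordism from $V_n$ to $V_{n+1}$. It gives morphisms
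\[
B\colon O_i\to O_{i+(1,0)},\qquad S\colon O_i\to O_{i+(1,1)},\qquad Q\colon O_i\to O_{i+(2,1)}.
\]
For $B$ the handle is undecorated, and for $S$ it is decorated by its core or cocore. For $Q$ we take the cobordism of $BS$ and insert the $\mu$-class of its $(-2)$-sphere. We use the same homology orientation on a given handle in all cases, and we shift the $O_i$ so that these morphisms are even.

Let $A$ be the quotient of $R[B,S,Q]$ by \eqref{eq:quartic}, graded by $\Z\oplus\Z/2$ as above. The group $\C^*\times\{\pm1\}$ acts freely on $\operatorname{Spec}A-\{B=S=0\}$. The quotient is $E$, with $\xi=S^2/B^2$ and $\eta=SQ/B^3$. The grading gives line bundles $L_i$ with $L_{(1,0)}=\cO(o)$ and $L_{(1,1)}=\cO(o')$. For $|i|>0$ we have $\RG(L_i)=A_i$.

\begin{lemma}\label{lem:ring}
For $|j|>|i|$, words in $B,S,Q$ give an isomorphism $A_{j-i}\otimes_R\Rh\cong\Hom(O_i,O_j)$. For admissible $Y$, they give an isomorphism $A_{j-i}\otimes_RI(Y)\cong I(Y\#(-V_i\cup V_j))$.
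\end{lemma}
\begin{proof}
Put $n=|j|-|i|$. Attach a $0$-framed $2$-handle to $-V_i\cup V_j$ along $c$, and cap off the multicurve with copies of its core. This is a cobordism to $S^3$, whose second homology is generated by a class $\Sigma$. Inserting $e^{t\mu(\Sigma)}$ gives a map
\[
\mathrm{ev}\colon I(Y\#(-V_i\cup V_j))\to I(Y)[[t]].
\]
Let $\rho\colon I(Y)\to I(Y\#(-V_i\cup V_i))$ be the $1$-handle map, and let $\omega$ be a word of degree $j-i$.

The last handle in $\mathrm{ev}\circ\omega\circ\rho$ cancels the first, leaving an $n$-fold blow-up of $Y\times[0,1]$. Its exceptional classes $e_1,\dots,e_n$ correspond to the handles of $\omega$. We have $\Sigma=\sum e_a$, the sphere belonging to a letter $Q$ is $e_a-e_{a+1}$, and the decoration is $\sum\pm e_a$ over the handles of type $S$. By the blow-up formula, $\mathrm{ev}\circ\omega\circ\rho$ is multiplication by $\pm\omega(B(t),S(t),Q(t))$. The sign has one factor depending only on $|i|$ and $|j|$, and one factor for the orientation of each decoration. We absorb these into $\mathrm{ev}$, $S$ and $Q$.

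The $n$ monomials of degree $j-i$ that are at most linear in $Q$ form an $R$-basis of $A_{j-i}$. Their series have distinct orders of vanishing and leading coefficient $1$. So the image of $\mathrm{ev}$ contains $A_{j-i}\otimes_RI(Y)$, which has dimension $n\dim I(Y)$. By induction with the exact triangle, the source of $\mathrm{ev}$ has at most this dimension. Hence $\mathrm{ev}$ is an isomorphism onto $A_{j-i}\otimes_RI(Y)$. Finally, take $Y=-Z_k$ and pass to the limit. The classes $\rho(\varepsilon_k)$ represent the identity of $O_i$.
\end{proof}

\begin{lemma}\label{lem:koszul}
The Koszul complex $O_i\to O_{i+(1,0)}\oplus O_{i+(1,1)}\to O_{i+(2,1)}$ on $B$ and $S$ has a unique totalization in $\cD$, and it is zero.
\end{lemma}
\begin{proof}
Uniqueness holds because $\Hom(O_i,O_{i+(2,1)})$ has no odd part. One totalization is the square of two parallel $2$-handles. On each closure, this computes the homology of the manifold obtained by $0$-surgery on both copies of $c$, with a core added for $B$ but not for $S$. The annulus between the two copies closes up to an odd sphere, so this homology vanishes.
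\end{proof}

\subsection{The functor from sheaves}
Let $D(E)$ be the $\Z/2$-graded derived category of quasi-coherent sheaves on $E$. For a complex $\cL$, write $\cL^\tor$ for the fiber of $\cL\to\cL[U^{-1}]$. The surface $E$ is smooth and is covered by two affine sets. Therefore
\begin{equation}\label{eq:HH}
\Ext^3_{E\times E}(\cO_\Delta,\cO_\Delta)=H^1(\Lambda^2\cT),\qquad\Ext^r_{E\times E}(\cO_\Delta,\cO_\Delta)=0\quad(r\ge4),
\end{equation}
where $\cT$ is the tangent bundle of $E$.

\begin{proposition}\label{prop:G}
There is a functor $G\colon D(E)\to\cD$, preserving cones and sums, with $G(L_i)=O_i$ compatibly with the action of $A$. It satisfies $G(\cL^\tor)\cong G(\cL)$.
\end{proposition}
\begin{proof}
Let $\cA$ be the category with objects $i\in\Z\oplus\Z/2$ and morphisms $\cA(i,j)=A_{j-i}$. By Lemma~\ref{lem:ring}, $i\mapsto O_i$ is a functor on homology. The obstructions to lifting it to an $A_\infty$-functor lie in the Hochschild cohomology $\mathit{HH}^r(\cA,-)$ for $r\ge3$, with coefficients in the part of $\Hom(O_i,O_j)$ of parity $r$.

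Hochschild cochains involve only pairs with $|j|>|i|$ or $j=i$. A bimodule concentrated on the pairs $j=i$ has no cohomology above degree $1$, since $\cA(i,i)=\C[x]$. So the obstructions vanish for odd $r$. For the same reason, when $r\ge4$ is even we may replace the coefficients by $\RG(L_{j-i})\otimes_R\Rh$. This is the bimodule of derived sections of $\cO_\Delta\otimes_R\Rh$, and the diagonal bimodule of $\cA$ sheafifies to $\cO_\Delta$. By adjunction, the obstruction group is $\Ext^r(\cO_\Delta,\cO_\Delta)\otimes_R\Rh$, which is zero by \eqref{eq:HH}.

We obtain a functor from complexes of graded $A$-modules to $\cD$. The category $D(E)$ is the quotient of the source by the localizing subcategory generated by the Koszul complexes on $B$ and $S$. So the functor descends, by Lemma~\ref{lem:koszul}. Finally, $G(L_i[U^{-1}])=0$ because $U$ is nilpotent on the homology of every closure.
\end{proof}

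Let $\cD_0\subset\cD$ be the localizing subcategory generated by the $O_i$. By Lemma~\ref{lem:koszul}, any two consecutive values of $|i|$ suffice to generate it. So a morphism in $\cD_0$ is an isomorphism if it induces one on $\Hom(O_l,-)$ for all $|l|\ll0$.

\begin{lemma}\label{lem:objects}
The following hold, with isomorphisms understood up to shift.
\begin{enumerate}
\item $\cD_0$ is preserved by $F_\sP$ and by undecorated mapping cylinders.
\item The cones of $B$ and $S$ are $[V_\infty]$, with suitable multicurves.
\item For closed admissible $Z$, we have $[V_i\#Z]\cong G(L_i\otimes_RI(Z))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is clear for $\sP$ and $\sD$. Some mapping class takes $V_0,V_1,V_2$ to $V_1,V_\infty,V_{-1}$. Applying it to Lemma~\ref{lem:koszul} shows that $[V_\infty]\in\cD_0$ for both multicurves. The twist along $c'$ takes $V_0,V_1$ to $V_0,V_\infty$, so it preserves $\cD_0$. The two twists generate $SL_2(\Z)$ as a monoid.

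(2) The next map in the exact triangle has target $[V_\infty]$. Its composite with $B$ or $S$ is zero by Lemma~\ref{lem:hom}, so it extends over the cone. Both $B$ and $S$ are injective on $\Hom(O_l,-)$ for $|l|\ll0$. Exactness of the triangle then shows that the extension is an isomorphism on these groups.

(3) Write $I(Z)=\bigoplus R/(p_a)$ with homogeneous generators. Each generator gives, by a $1$-handle, a morphism $O_i\to[V_i\#Z]$ killed by $p_a$. Together these extend to a morphism $G(L_i\otimes_RI(Z))\to[V_i\#Z]$. By Lemmas~\ref{lem:limit} and~\ref{lem:ring}, it is an isomorphism on $\Hom(O_l,-)$ for $|l|<|i|$. It remains to show that $[V_i\#Z]\in\cD_0$.

Let $N$ be $0$-surgery on the trefoil with a meridian as multicurve, so that $I(N)=R/U$. The filling $V_i\#N$ is built from solid tori using $\sP$ and mapping cylinders. Hence the claim holds for $N$, and $[V_i\#N]$ is the cone of $U$ on $O_i$. For general $Z$, the module $I(Z\#N)$ is free over $R/U$ in each parity. A choice of basis lifts, as in Section~\ref{sec:sums}, to a morphism from a sum of shifts of $[V_i\#N]$ to $[V_i\#Z\#N]$. This is an isomorphism by \eqref{eq:fukaya} and the five lemma. So $F_\sP([V_i\#Z],-)$ takes $[V_0\#N]$ into $\cD_0$. But $O_0=G(\cO^\tor)$ lies in the localizing subcategory generated by $[V_0\#N]=G(\cO/U)$. Therefore $[V_i\#Z]=F_\sP([V_i\#Z],O_0)$ lies in $\cD_0$.
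\end{proof}

\subsection{Generation}
For $n=12$ or $24$, let $W_n$ be the cobordism obtained from $T\times[0,1]$ by attaching $n$ handles with framing $-1$ at distinct levels, alternately along $c$ and $c'$. Decorate the first handle by its cocore and leave the others undecorated.

\begin{lemma}\label{lem:vanish}
For at least one value of $n$, the cobordism $W_n$ induces zero on $I(Y)$ whenever $T\times[0,1]$ is embedded in an admissible $Y$ away from the multicurve.
\end{lemma}
\begin{proof}
The product of twelve such twists is trivial. So $W_n$ is an elliptic fibration over a disk, and its boundary is $T^3$ with an admissible bundle. The map on $I(Y)$ factors through the relative invariant of $W_n$ in $I(T^3)$. Now $W_{24}$ is the fiber sum of $W_{12}$ with an undecorated rational elliptic surface, for which $\frac32(\chi+\sigma)=6$. So the degrees of the two relative invariants differ by $2$ mod $4$. Since $I(T^3)$ lies in one degree mod $4$, one of them vanishes.
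\end{proof}

We fix such an $n$ from now on.

\begin{theorem}\label{thm:cat}
The functor $G$ restricts to an equivalence $D_U(E)\to\cD$.
\end{theorem}
\begin{proof}
The sheaves $L_i/U$ are compact generators of $D_U(E)$. Their images are representable by Lemma~\ref{lem:objects}(3), and hence compact. The functor $G$ is bijective on $\Hom(L_i,L_j/U)$ for $|j|>|i|$ by Lemma~\ref{lem:ring}. By the Koszul complexes it is bijective for all $i$ and $j$. It follows that $G$ is fully faithful on $D_U(E)$, with image $\cD_0$.

Let $X$ be any filling, and apply $W_n$ in a collar of its boundary. Up to a mapping class, each handle induces $F_\sP(B,1)$ or $F_\sP(S,1)$. By Lemma~\ref{lem:objects}(2), its cone is the object of a connected sum of a solid torus and a closed manifold. This lies in $\cD_0$, by Lemmas~\ref{lem:hom} and~\ref{lem:objects}. So the cone of the composite lies in $\cD_0$. The composite is zero by Lemmas~\ref{lem:vanish} and~\ref{lem:hom}, so a shift of $[X]$ is a summand of that cone. Thus $\cD_0=\cD$.
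\end{proof}

\section{The gluing theorem}\label{sec:trace}

By Theorem~\ref{thm:cat} and Morita theory \cite{To,BFN}, the multimodule of a piece $M$ with $k$ boundary tori corresponds to an integral kernel $\cK(M)\in D_U(E^k)$. Both the tensor product over $\cC$ and the Hochschild complex correspond to restriction to a diagonal followed by pushforward. In view of Lemmas~\ref{lem:sep} and~\ref{lem:hom}, the next proposition completes the proof of Theorem~\ref{thm:glue}.

The homology sheaves of a kernel are determined, functorially, by the homology of the multimodule. Indeed, $L_i^\tor$ is the colimit of the shifted sheaves $L_i/U^{2k-1}$, and these are summands of representable objects by Lemma~\ref{lem:objects}(3).

\begin{proposition}
The gluing map for two tori of the same piece is a quasi-isomorphism if some boundary remains, or if the piece is admissible.
\end{proposition}
\begin{proof}
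After filling the other tori, we have an admissible piece $M$ with one incoming and one outgoing torus. Let $K(M)$ be the cone of its gluing map. If a piece $M^+$ has further incoming tori, the cone of its gluing map is a functor $K^+$ of the corresponding objects of $\cD$. It preserves cones and sums. Since gluing maps commute, its value on fillings $X_1,X_2,\dots$ is $K(M^+\cup X_1\cup X_2\cup\cdots)$.

\emph{Step 1.} Suppose that $M=X\#-X'$ for fillings $X$ and $X'$. Form $M^+$ by attaching $\sP$ to the outgoing torus. Then $K^+(O_0)=K(M)$ and $K^+([V_0\#T^3])=K(M\#T^3)$. Since $[V_0\#T^3]=G(\cO/U)$ generates $O_0$, it suffices to treat $M\#T^3$.

Put $X_1=X\#T^3$ and $X_1'=X'\#T^3$. Apply excision along tori in the two copies of $T^3$ to the product of the units of $X_1$ and $X_1'$. By Yoneda's lemma, the resulting class defines a morphism of bimodules
\[
\cC(-,X_1)\otimes\cC(X_1',-)\to C_{M\#T^3},
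\]
which is the excision map on the homology of every closure. It is therefore an isomorphism on the summand where the two point classes agree, and zero on the complementary summand.

The Hochschild homology of the source is $I(-X_1'\cup X_1)$. The complementary summand contributes nothing to it, since this manifold is connected. So this is also the Hochschild homology of the target. The gluing map on it is induced by the excision handle, a unit, and a handle $X_1'\times[-1,1]$. The last two cancel. What remains is the excision cobordism of $-X_1'\cup X_1$, which induces an isomorphism.

\emph{Step 2.} For general $M$, form $M^+$ by attaching a chain of $10n$ copies of $\sP$, conjugated by mapping classes so that their fibers are alternately $c$ and $c'$. Then $K^+(O_0,\dots,O_0)=K(M)$. Apply $B$ or $S$ in each variable, so as to perform ten copies of $W_n$.

Filling any one variable by $V_\infty$ produces a piece as in Step 1. By Lemma~\ref{lem:objects}(2), each of the $10n$ morphisms therefore induces an isomorphism on $K^+$.

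On the other hand, each copy of $W_n$ induces zero on the homology of the target of the gluing map, by Lemma~\ref{lem:vanish}. By the same lemma, it induces zero on the homology sheaves of the kernel on $E\times E$. Sheaves on $E\times E$ have injective dimension at most $4$, so a composite of five such morphisms of kernels is zero. Five copies of $W_n$ thus induce zero on the homology of both the source and the target of the gluing map. Ten copies then induce zero on the homology of its cone. Hence $K(M)$ is acyclic.
\end{proof}

\section{The isomorphism theorem for plumbings}\label{sec:iso}

\subsection{Deformations of kernels}
Let $\cL$ be a coherent sheaf on the fiber product $E\times_R\dots\times_RE\subset E^{k+1}$, flat over $R$. A \emph{deformation} of $\cL$ is an object of $D_U(E^{k+1})$ with the same homology as $\cL^\tor$, up to shift. Since gradings are only mod $2$, it need not be isomorphic to $\cL^\tor$.

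By homological perturbation, a deformation is obtained from a resolution of $\cL^\tor$ by adding terms $\alpha_3+\alpha_5+\cdots$ to the differential, with $\alpha_r$ of degree $r$. The first nonzero term is a cocycle. It defines the \emph{leading class} in
\[
\Ext^r(\cL^\tor,\cL^\tor)=\Ext^r(\cL,\cL)\otimes_R\Rh .
\]
If this class vanishes, the term can be removed by conjugation. Isomorphic deformations have the same leading class, up to an automorphism of the homology. When kernels are composed, their lowest-order terms add.

Let $M$ have one outgoing and $k$ incoming tori. Suppose that, in large degrees and in a single parity,
\begin{equation}\label{eq:test}
\Hom(O_{-i_0},F_M(O_{i_1},\dots,O_{i_k}))\cong H^0(\cL\otimes(L_{i_0}\boxtimes\dots\boxtimes L_{i_k}))\otimes_R\Rh,
\end{equation}
compatibly with the $k+1$ actions of $A$. Then $\cK(M)$ is a deformation of $\cL$. This is because the derived sections of $\cK(M)\otimes(L_{i_0}\boxtimes\dots\boxtimes L_{i_k})$ are obtained by applying $(\cdot)^\tor$ to the morphism complex on the left.

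\subsection{The pair of pants}

\begin{proposition}\label{prop:pants}
The equivalence of Theorem~\ref{thm:cat} can be chosen so that $F_\sP$ is the derived tensor product, up to shift.
\end{proposition}
\begin{proof}
We first check \eqref{eq:test} for the small diagonal in $E^3$. Under the identifications $F_\sP(O_i,O_j)\cong O_{i+j}$, the morphisms $B$ and $S$ in either variable become $\pm B$ and $\pm S$. All the arrows $B$ and one arrow $S$ form a spanning tree on the objects of $\cA$. The product of two trees is simply connected, so we may make all signs positive along this tree in both variables.

Now invert $B$ and $S$, which are not zero divisors. In each variable, $F_\sP$ acts on morphisms through an endomorphism of the commutative ring $(A\otimes_R\Rh)[B^{-1},S^{-1}]_0$. This endomorphism does not depend on the other variable. It is the identity, because $F_\sP(-,O_0)$ and $F_\sP(O_0,-)$ are isomorphic to the identity functor. So all three actions of $A$ are by multiplication, and $\cK(\sP)$ is a deformation of the structure sheaf of the small diagonal.

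Identify the normal bundle of the small diagonal in $E^{k+1}$ with $\cT^{\oplus k}$ by subtracting the outgoing coordinate. Its group $\Ext^r$ is an extension of $H^0(\Lambda^r(\cT^{\oplus k}))$ by $H^1(\Lambda^{r-1}(\cT^{\oplus k}))$. We suppress the factor $\Rh$. For $k=2$, the leading class $\alpha$ can thus have components only in
\[
H^0(\Lambda^3(\cT^{\oplus2})),\qquad H^1(\Lambda^2(\cT^{\oplus2})),\qquad H^1(\Lambda^4(\cT^{\oplus2})).
\]
Diffeomorphisms show that $F_\sP$ is commutative and associative up to isomorphism. Automorphisms of the homology are scalars in $\Rh$, so they do not affect leading classes. Hence $\alpha$ is invariant under the exchange of the two summands of $\cT^{\oplus 2}$, and
\begin{equation}\label{eq:cocycle}
(a,a,b)_*\alpha+(a,b,0)_*\alpha=(a,b,b)_*\alpha+(0,a,b)_*\alpha .
\end{equation}
Here each term is the pushforward along an embedding $E^3\to E^4$ that repeats a coordinate. We have named it by the induced map $\cT^{\oplus2}\to\cT^{\oplus3}$ of normal bundles, whose exterior powers give its action on the components above. (This is the cocycle condition of Davydov and Yetter for tensor products.) We treat the three components in turn.

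We have $\Lambda^3(\cT^{\oplus2})=(\Lambda^2\cT\otimes\cT)\oplus(\cT\otimes\Lambda^2\cT)$. The part of \eqref{eq:cocycle} in $\cT^{\otimes3}$ equates the two summands of $\alpha$. These subbundles of $\cT^{\otimes 3}$ meet in $\Lambda^3\cT=0$, so the first component vanishes.

Next, $\Lambda^2(\cT^{\oplus2})=\Lambda^2\cT\oplus(\cT\otimes\cT)\oplus\Lambda^2\cT$. The parts of \eqref{eq:cocycle} in the first and last copies of $\Lambda^2\cT$ show that $\alpha\in H^1(\cT\otimes\cT)$. The exchange acts here by $a\otimes b\mapsto-b\otimes a$. So $\alpha$ is the image of a class $\theta\in H^1(\Lambda^2\cT)$. By \eqref{eq:HH}, each of $\pm\theta$ is the leading class of a deformation $\Psi$ of the identity functor, and these two deformations are inverse to each other. Conjugating $F_\sP$ by $\Psi$ changes $\alpha$ by
\[
\pm\big((a,a)_*-(a,0)_*-(0,a)_*\big)\theta=\pm\alpha .
\]
We may therefore compose the equivalence with $\Psi$ to remove the class of degree $3$. This does not affect the earlier statements about $G$, since $\Psi$ fixes the objects $L_i^\tor$ and the action of $A$ on them.

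Finally, $\Lambda^4(\cT^{\oplus2})=\Lambda^2\cT\otimes\Lambda^2\cT$. Only the first term of \eqref{eq:cocycle} has a part in $\cT\otimes\cT\otimes\Lambda^2\cT$, and that map is a split injection. So the class of degree $5$ vanishes as well.
\end{proof}

We fix this equivalence. Since $\sD=\sP\cup V_1$, the functor $F_\sD$ is the tensor product with $\cO(o)$.

\subsection{Edges}
Let $\Phi$ be the integral functor with kernel $\cJ_+$. By \cite{BK}, it is an equivalence, and $(F_\sD\Phi F_\sD)^2\cong\iota^*[-1]$.

\begin{proposition}\label{prop:edge}
Up to shift, $F_\sH\cong\Phi$, and the mapping cylinder of $-1\in SL_2(\Z)$ acts by $\iota^*$.
\end{proposition}
\begin{proof}
The $(-1)$-, $0$- and $\infty$-surgeries on $c'$ give exact triangles for the closures of
\[
\sH\to V_0\#-V_0\to T\times[0,1],
\]
where the second handle is undecorated. By Lemma~\ref{lem:ring}, the left sides of \eqref{eq:test} for the last two pieces are $A_{i_0}\otimes_RA_{i_1}\otimes_R\Rh$ and $A_{i_0+i_1}\otimes_R\Rh$. The first is generated, under the two actions of $A$, by the $1$-handle morphism $O_0\to[V_0\#(S^1\times S^2)]$. The second $2$-handle cancels this $1$-handle, so the map between the two groups is multiplication. It is surjective in large degrees. Its kernel therefore gives \eqref{eq:test} for $\sH$, with $\cL=\cJ_+$.

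Thus $F_\sH\cong\Phi\Psi$ for a deformation $\Psi$ of the identity. Conjugation by a line bundle acts trivially on the local Ext sheaves of $\cO_\Delta$, and hence on the group $H^1(\Lambda^2\cT)$ that classifies $\Psi$. So $\Psi$ commutes with $F_\sD$.

The braid relation $\sH\sD\sH\cong\sD\sH\sD$ holds, since both sides have multicurve $c+c'$ mod $2$. Therefore, up to shift,
\[
F_\sH\cong(F_\sD F_\sH)F_\sD(F_\sD F_\sH)^{-1}\cong F_\sD\Phi F_\sD\Phi^{-1}F_\sD^{-1}.
\]
The kernel on the right comes from a $\Z$-graded complex. Over each of $x=\pm2$, its total homology is that of $\cJ_+^\tor$, which is indecomposable because its endomorphism ring is $\C[[U]]$. So that homology lies in a single degree, and the kernel is a shift of $\cJ_+^\tor$.

Finally, $(\sD\sH\sD)^2$ is the mapping cylinder of $-1$, and its multicurve is zero mod $2$.
\end{proof}

Let the \emph{cup} be the product of an annulus and a circle, with both tori outgoing. We parametrize it so that the two curves $c$ agree and the two curves $c'$ are opposite.

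\begin{lemma}\label{lem:cup}
The kernel of the cup is $\cO_\Delta^\tor$, up to shift.
\end{lemma}
\begin{proof}
For admissible $X$ we have $I(-V_0\cup X)\cong\Hom(O_0,[X])$, naturally in $X$, by Lemmas~\ref{lem:limit} and~\ref{lem:hom}. So $\cK(-V_0)$ is a deformation of $\cO_E$. It is trivial because $H^r(\cO_E)=0$ for $r\ge3$. By Proposition~\ref{prop:pants}, the piece $-V_0\cup\sP$ has kernel $\cO_\Delta^\tor$. Gluing it to one torus of the cup therefore leaves the kernel unchanged. The result of this gluing is $T\times[0,1]$.
\end{proof}

\subsection{Assembling the graph}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a spanning tree of $\Gamma$ with a root $v_0$. At each vertex $v$, take a chain of copies of $\sP$ and fill one incoming torus with $V_{i_v}$, where $i_v=(m_v+d_v,\lambda_v+d_v)$. Attach $g_v$ cups to pairs of its other incoming tori. For an edge of the spanning tree, join the outgoing torus of the child to an incoming torus of the parent through $\sH$. For any other edge, join incoming tori at its two ends through a cup and $\sH$. On negative edges, also insert the mapping cylinder of $-1$. This gives a filling $X$.

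We claim that $-V_0\cup X=(Y_\Gamma,\lambda)$. The mapping class of $\sD\sH\sD$ exchanges $c$ and $c'$ up to sign, so it is the plumbing map. Gluing by $\sH$ is therefore plumbing, with the Euler number lowered by one at each end. In a copy of $\sH$ from $w$ to $v$, the fibers satisfy $c'=c_v-c_w$. This shows that the edge is positive, and that its multicurve contributes one fiber mod $2$ at each end. The claim follows.

Now apply Theorem~\ref{thm:glue}, with the kernels of Propositions~\ref{prop:pants} and~\ref{prop:edge} and Lemma~\ref{lem:cup}. The copies of $\sP$ at $v$ identify all the variables there with one copy of $E$. The solid torus contributes $L_{i_v}$, which is the line bundle in \eqref{eq:F}. Each of the $g_v$ cups contributes $\mathbf L\Delta^*\cO_\Delta$, which is $\Omega^\bullet$ by the Hochschild--Kostant--Rosenberg theorem. Each edge contributes $\cJ_\pm$. By base change and the projection formula,
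\[
\cK(X)\cong\mathcal M^\tor,\qquad\text{where }\mathcal M=\mathbf Rp_{v_0*}\cF(\Gamma,\lambda).
\]
Since $\Gamma$ is connected, the support of $\cF(\Gamma,\lambda)$ is proper over $E$. So $\mathcal M$ is perfect, and
\[
I^-(Y_\Gamma,\lambda)=\Hom(\cO^\tor,\mathcal M^\tor)=H^*(E,\mathcal M)\otimes_R\Rh .
\]
Similarly, Lemma~\ref{lem:objects}(3) gives
\[
I(Y_\Gamma\#Z)=\Hom([V_0\#-Z],[X])=\Hom(\cO\otimes_RI(Z)^*,\mathcal M).
\]
Up to shift, this is the homology of $\RG(\mathcal M)\otimes_R^{\mathbf L}I(Z)$. For $I^\#$, take $Z=T^3$. The contributions of $x=2$ and $x=-2$ are exchanged by the automorphism $(x,\xi,\eta)\mapsto(-x,-\xi,\sqrt{-1}\,\eta)$ of $E$.
\end{proof}

\subsection{The remaining bundles}
Suppose that $\lambda$ is not homologous mod $2$ to a sum of fibers. Call an edge \emph{odd} if its torus is odd. We may represent $\lambda$ by the following curves:
\begin{itemize}
\item oriented loops that together cross each odd edge once and avoid the handles of the base surfaces;
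\item $b_v\in\{0,1\}$ nonseparating curves in the base surface at each vertex $v$;
\item $\lambda_v$ fibers at each vertex $v$.
\end{itemize}
Let $2a_v$ be the number of odd edges at $v$, and let $\nu\in E$ be the node of the fiber $x=2$.

\begin{proposition}\label{prop:odd}
Form $\cF'$ from \eqref{eq:F} by omitting the factors of the odd edges and replacing $(\Omega^\bullet)^{\otimes g_v}$ with the derived tensor product $(\Omega^\bullet)^{\otimes(g_v-b_v)}\otimes\cO_\nu^{\otimes(a_v+b_v)}$. Then
\[
I(Y_\Gamma,\lambda)\cong H^*(E^\cV,\cF')\otimes_\C R/U .
\]
\end{proposition}
\begin{proof}
There is an odd torus, so $U=0$ and it suffices to find the eigenspace $x=2$. Excision lets us exchange the sides of two odd tori. Applied with a torus bundle, it also lets us change the gluing map along one of them. In this way we cut all the odd edges and glue the resulting tori in pairs at each vertex. This replaces $\Gamma$ by a disjoint union of graphs, in which $v$ has $g_v-b_v$ ordinary handles and $a_v+b_v$ copies of a filling $X$. Here $X$ is a punctured torus times a circle, and its multicurve is a nonseparating curve in the base.

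It remains to find $\cK(X)$. Each $-V_i\cup X$ is a torus bundle with odd fiber, so its homology is $R/U$. Hence $\cK(X)$ is the structure sheaf of one point in each nodal fiber, up to shift. The manifold $\sP\cup V_\infty\cup X$ contains an odd sphere, so by Lemma~\ref{lem:objects}(2) these points do not lie on $o$ or $o'$. They are fixed by $\iota$, because $X$ has a diffeomorphism that restricts to $-1$ on the boundary and preserves the multicurve mod $2$. So they are the nodes. The proof of Theorem~\ref{thm:main} now applies to each component.
\end{proof}

\section{Lattice homology and an example}\label{sec:lat}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Since $\Gamma$ is a tree, we may take all edges positive. Write $\cF=\cF(\Gamma,\emptyset)$. The sheaf $\cJ_+$ is flat over either factor, and its fibers are torsion-free. Adding one leaf at a time shows that $\cF$ is a sheaf on the fiber product over $R$. It is flat over $R$ and torsion-free on each fiber.

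By the theorem on formal functions, we may complete $E$ along either nodal fiber. The completion is the Tate curve $\mathbb G_m/q^\Z$ \cite[Chapter VII]{DR}. Here $q$ is a uniformizer, because $E$ is smooth, and $o$ and $o'$ are the sections $z=1$ and $z=-1$. The Tate curve has two affine \'etale charts, with $q$-adically completed coordinate rings
\[
K_1=\C[[q]]\langle z,q/z\rangle,\qquad K_0=\C[[q]]\langle z^{\pm1}\rangle .
\]
Its structure sheaf is resolved by the direct images of these charts, with differential $f(z)\mapsto f(z)-f(qz)$. This resolution splits \'etale locally. So the cohomology of $\cF$ is computed by a cube of modules indexed by $I\subset\cV$. The module at $I$ consists of the sections over the product of the charts $K_1$ for $v\in I$ and $K_0$ for $v\notin I$.

Let $\vartheta(z)=(1-z)\prod_{r\ge1}(1-q^rz)(1-q^r/z)$, so that $\vartheta(qz)=-z^{-1}\vartheta(z)$. Orient the edges, and put
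\[
\Theta=\prod_v\vartheta(z_v)^{m_v}\vartheta(-z_v)^{d_v}\prod_{e=vw}\vartheta(z_v/z_w)^{-1}.
\]
After inverting $q$, the sheaf $\cF$ is generated on each chart by $1/\Theta$. Since $\cF/q$ is torsion-free, such a section lies in $\cF$ exactly when it is regular at the generic points of the special fiber. These points correspond to the valuations with $\operatorname{val}(q)=1$ and $\operatorname{val}(z)=y\in\{0,1\}^I$.

For $y\in\Z$, the valuation of $\vartheta(\pm z)$ is $-y(y-1)/2$. So for $s\in\Z^\cV$, the valuation of $(-z)^s/\Theta$ is an integer-valued quadratic function of $y\in\Z^\cV$ that vanishes at $0$. Its quadratic part is
\[
\tfrac12\sum_v(m_v+d_v)y_v^2-\tfrac12\sum_{e=vw}(y_v-y_w)^2=\tfrac12(y,y).
\]
It therefore equals $-w_k(y)$ for a characteristic vector $k$, and $s\mapsto k$ is a bijection. Write $f_k=(-z)^s/\Theta$. The module at $I$ then has topological basis $q^{w(k,I)}f_k$.

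The substitution $z_v\mapsto qz_v$ multiplies $1/\Theta$ by a power of $q$ times $(-1)^{m_v+d_v}z^{v^*}=(-z)^{v^*}$. So it takes $f_k$ to $q^{-w_k(v)}f_{k+2v^*}$. Hence $[k,I]\mapsto q^{w(k,I)}f_k$ identifies $\CL(\Gamma)^\wedge$, with $U$ renamed $q$, with the total complex of the cube. The homology is finitely generated over a discrete valuation ring, so its isomorphism class is unchanged when the uniformizer $q$ is replaced by $U$. Both claims now follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
We check Theorem~\ref{thm:main} on $S^1\times\Sigma_g$ with multicurve $S^1$. Put $L=\cO(o'-o)$, so that $\RG(L)=0$. Since $\Omega^2$ is trivial, the representation theory of $SL_2$ gives
\[
I(S^1\times\Sigma_g)\cong\bigoplus_{k=0}^g\Lambda_0^{g-k}(\C^{2g})\otimes H^*(E,L\otimes\operatorname{Sym}^k\Omega^1)
\]
as $R$-modules, where $\Lambda_0$ denotes the primitive part. Let $\mathfrak m$ be the ideal of the two nodes. The exact sequence $0\to\cO\,dx\to\Omega^1\to\mathfrak m\to0$ gives a filtration of $\operatorname{Sym}^k\Omega^1$ with quotients $\mathfrak m^j$ for $0\le j\le k$. Also $\RG(L\otimes\mathfrak m^j)\cong(\cO/\mathfrak m^j)[-1]$. So $H^*(E,L\otimes\operatorname{Sym}^k\Omega^1)$ has dimension
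\[
\sum_{j=0}^kj(j+1)=2\binom{k+2}{3}.
\]
This agrees with Mu\~noz's decomposition \cite{Mu}, whose $\Z/4$-graded group is half of ours.
\end{example}

\end{document}
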